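\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ev}{ev}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}\newcommand{\fN}{\mathfrak N}
\newcommand{\sM}{\mathsf M}\newcommand{\sP}{\mathscr P}
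\newcommand{\Mbar}{\overline{\mathcal M}}\newcommand{\Jbar}{\overline{\mathcal J}}
\newcommand{\bt}{\mathbf t}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Linear spaces and tropical correspondence in all genera]{Log Gromov--Witten invariants of linear spaces and tropical correspondence in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli stack of stable log maps of any genus to the complement of an essential hyperplane arrangement is, up to a log alteration, the zero scheme of a section of a vector bundle on a smooth proper Deligne--Mumford stack. This gives a closed formula for the virtual class in terms of the matroid of the arrangement. We deduce a tropical correspondence theorem for descendant log Gromov--Witten invariants in every genus and dimension, superabundant curves included, for all tropically smooth very affine varieties. In dimension one, the formula expresses Hurwitz numbers with arbitrary ramification as Chern numbers.
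\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theorems of Mikhalkin \cite{Mi} and Nishinou--Siebert \cite{NS} turn counts of curves in toric varieties into counts of tropical curves. Mandel and Ruddat \cite{MR} extended them to descendant log Gromov--Witten (GW) invariants in any dimension. Their result is complete in genus zero, and in higher genus it accounts for the non-superabundant part of the invariant.

One would like such a theorem in all genera and for any target with a smooth tropicalization. Such a target degenerates to a union of \emph{linear spaces}, by which we mean complements of essential hyperplane arrangements, and its tropicalization remembers only their matroids. Gluing formulas for such degenerations are now available. The missing ingredient is a formula for the contribution of a single vertex, that is, for the virtual class of curves of arbitrary genus in a linear space. Already in dimension one, this asks for a formula for all Hurwitz numbers of the sphere. This article provides:
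\begin{itemize}
\item a closed formula for the virtual class of any linear space, in every genus and for all contact orders, in which the linear space enters only through its matroid;
\item a correspondence theorem for descendant log GW invariants of all tropically smooth very affine varieties, with no restriction on genus, dimension or superabundance;
\item a Chern number formula for Hurwitz numbers with any number of arbitrary ramification profiles.
\end{itemize}

The difficulty is the usual one for the quantum Lefschetz principle. A compactified linear space $Y$ is cut out of a toric variety $X$ by a section of a globally generated bundle $\cQ$. In genus zero, the virtual class is the Euler class of $\pi_*f^*\cQ$. In positive genus this is no longer a vector bundle.

We proceed differently. The log tangent bundle of $Y$ is pulled back from the Artin fan, and a log map to $Y$ is the same as a tropical map together with a section of a vector bundle which is determined by that tropical map. The section must satisfy an open condition, namely that none of its coordinates vanishes anywhere. We relax the balancing condition and twist by a variable line bundle of degree zero. This can be done so that the tropical data form a \emph{proper} family on which the open condition is \emph{automatic}. The remaining condition is linear, and it cuts out the moduli stack with the correct obstruction theory.

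For toric targets, much has been learned since \cite{MR}. Parker \cite{Pa1} treated primary invariants of threefolds, and Bousseau \cite{Bo} treated surfaces with a $\lambda$-class insertion. Ranganathan and Urundolil Kumaran \cite{RUK} expressed all toric invariants through the log double ramification cycles of \cite{HMPPS}. Cela and Koyama \cite{CK} proved an enumerative correspondence in genus one. For non-toric linear spaces, Ranganathan and Usatine \cite{RU} studied the dependence of genus zero invariants on the matroid. In all genera, Faber and Pandharipande \cite{FP} determined the classes of Hurwitz loci recursively, and Maulik and Ranganathan \cite{MaR2} gave an algorithm which reconstructs the log GW cycles of any simple normal crossings pair from the absolute cycles of its strata. To our knowledge, no closed formula for general linear spaces was known in positive genus.

Several of our ingredients are borrowed. The description of the double ramification cycle as a Brill--Noether class on a compactified Jacobian \cite{Du,PRZ,Mo} is the rank one prototype of our formula. Quasistable twists come from \cite{Es,AP,HMPPS}. The bundles $\cS$ and $\cQ$ are the tautological bundles of \cite{BEST}. Viewing maps as sections over a Picard stack is standard, cf.\ \cite{CL}.

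\subsection{Statement of the main results}\label{MainResults}

Let $\Lambda\subset\CC^{m+1}$ be a linear subspace of dimension $r+1$ which lies in no coordinate hyperplane, and let $\sM$ be its matroid on $\{0,\dots,m\}$. Let $T\subset\PP^m$ be the dense torus, with cocharacter lattice $N=\{w\in\ZZ^{m+1}\mid w_0=0\}$. We call $U=\PP(\Lambda)\cap T$ a \textbf{linear space}. Fix a smooth projective fan $\Sigma$ in $N_\RR$ refining the fan cut out by the hyperplanes $w_a=w_b$. Let $X$ be its toric variety, $\cA=[X/T]$ its Artin fan, and $Y\subset X$ the closure of $U$. Then $Y\setminus U$ is a simple normal crossings divisor, and we give $Y$ the corresponding log structure.

The matroid enters only through the piecewise linear functions
\begin{equation}\label{sigma}
\sigma_j(w)=\max\big\{c\ \big|\ \rk_\sM\{a\mid w_a\ge c\}>j\big\},\qquad j=0,\dots,r.
\end{equation}
These are the weights of the elements of a basis of maximal $w$-weight, in decreasing order. For example, if $U$ is $\PP^1$ minus $m+1$ points, then $\sigma_0$ and $\sigma_1$ are the largest and the second largest coordinate. Each $\sigma_j$ defines a line bundle $\cL_{\sigma_j}$ on $\cA$.

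Fix a genus $g$ and a degree $\Delta=(v_1,\dots,v_n)\in N^n$ with $\sum v_i=0$ and $2g-1+n>0$. Let $\cM$ be the stack of basic stable log maps to $Y$ of genus $g$, with markings $p_1,\dots,p_n$ of contact orders $v_i$ and one more marking $x=p_0$ of contact order zero.

In \S\ref{Ambient} we construct a smooth proper Deligne--Mumford stack $\cB$ which depends on $g$, $\Delta$ and $\Sigma$, but not on $\Lambda$. It is a log alteration of $\Jbar\times X$, where $\Jbar\to\Mbar_{g,n+1}$ is a compactified Jacobian. It carries a marked prestable curve $\pi\colon\cC\to\cB$, a line bundle $L$ on $\cC$, and a log map $h\colon\cC\to\cA$. Put
\[
F=\bigoplus_{j=0}^r L\otimes h^*\cL_{\sigma_j},\qquad R=(r+1)g+\sum_{i,j}\sigma_j(v_i),
\]
and
\begin{equation}\label{Omega}
\Omega_\sM=c_{m-r}(-x^*F)\cdot c_R\big(-\mathbf R\pi_*F(-x)\big)\in A^*(\cB).
\end{equation}

\begin{thm}\label{MainFormula}
There is a closed substack $\iota\colon Z\to\cB$, a log alteration $\nu\colon Z\to\cM$, and a class $[Z]^{\vir}\in A_*(Z)$ such that
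\[
\nu_*[Z]^{\vir}=[\cM]^{\vir}\qquad\text{and}\qquad \iota_*[Z]^{\vir}=\Omega_\sM\cap[\cB].
\]
For all $s_i\ge0$, $\gamma_i\in A^*(\cA)$ and $\xi\in A^*(\Mbar_{g,n+1})$, we have
\begin{equation}\label{Numbers}
\int_{[\cM]^{\vir}}\xi\prod_{i=0}^n\psi_i^{s_i}\ev_i^*\gamma_i
=\int_{\cB}\Omega_\sM\;\xi\prod_{i=0}^n\psi_i^{s_i}\,(h\circ p_i)^*\gamma_i .
\end{equation}
\end{thm}

Here $A^*(\cA)$ is the ring of piecewise polynomials on $\Sigma$. It surjects onto the Chow ring of $Y$ and of each closed stratum of $Y$, so \eqref{Numbers} covers all incidence conditions.

\begin{cor}\label{MatroidCor}
In every genus, the descendant log GW invariants of $Y$, and the corresponding classes in the Chow ring of $\Mbar_{g,n+1}$, depend on $\Lambda$ only through $\sM$.
\end{cor}

This is not a consequence of deformation invariance, since the realization space of a matroid can be disconnected. Note also that \eqref{Omega} makes sense for loopless matroids which are not realizable.

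Now let $W$ be a subvariety of a torus over $\CC(t)$. We call $W$ \textbf{tropically smooth} if its initial degenerations are smooth and $\trop W$ is a smooth tropical variety in the sense of \cite{IKMZ}. The latter means that all weights are one and that the star of every point is the Bergman fan of a matroid in suitable lattice coordinates. For example, a hypersurface is tropically smooth if the valuations of its coefficients induce a unimodular triangulation of its Newton polytope.

\begin{thm}\label{MainCorr}
Let $W$ be tropically smooth, and let $\overline W$ be a simple normal crossings compactification as in \S\ref{Degen}. For $2g-2+n>0$, and for descendant insertions with classes $\gamma_i$ restricted from the ambient toric variety,
\[
\big\langle\psi^{s_1}\gamma_1,\dots,\psi^{s_n}\gamma_n\big\rangle^{\overline W(\log\partial\overline W)}_{g,\Delta}=\sum_\Gamma\Mult(\Gamma).
\]
The sum is over the finitely many rigid tropical curves of genus $g$ and degree $\Delta$ in $\trop W$, superabundant or not. The multiplicity is the Chern number \eqref{MultGamma}, which is defined in terms of $\Gamma$, $\trop W$ and the tropical insertions alone.
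\end{thm}

By deformation invariance, Theorem~\ref{MainCorr} applies for instance to a smooth hypersurface of any degree and dimension in projective space, relative to a transverse coordinate simplex.

We point out the limits of these results. The counts are virtual. As in \cite{MR}, they are relative to the full boundary, and we do not treat the absolute invariants of $\overline W$. The multiplicities are in general Chern numbers rather than lattice indices. Finally, Theorem~\ref{MainCorr} relies on the log degeneration formula, which we quote as Theorem~\ref{DegFormula}. Theorem~\ref{MainFormula} does not.

\subsection{Notation}

We work over $\CC$, Chow groups have rational coefficients, and log structures are fine and saturated (fs).

For an integral piecewise linear function $\varphi$ on $\Sigma$, let $\cL_\varphi=\cO_X(-\sum_\rho\varphi(u_\rho)D_\rho)\subset\CC(X)$, where $u_\rho$ is the primitive generator of the ray $\rho$. We use the same notation for its descent to $\cA$. On a log curve $C$, a section $\alpha$ of $\overline M_C^{\mathrm{gp}}$ is a piecewise linear function with integer slopes on the tropicalization. We write $\cL_\alpha$ for the line bundle whose nowhere vanishing sections are the lifts of $\alpha$ to $M_C^{\mathrm{gp}}$. Its degree on a component is minus the sum of the outgoing slopes of $\alpha$, legs included. A log map $h\colon C\to\cA$ is the same as a piecewise linear map to $N_\RR$ which sends each cone of the tropicalization into a cone of $\Sigma$, and $h^*\cL_\varphi=\cL_{\varphi\circ h}$.

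A \textbf{log alteration} is a morphism induced by a subdivision of cones together with a passage to finite index sublattices. Log alterations are proper, log \'etale and stable under fs base change. They are isomorphisms where the log structure is trivial.

\section{Tropical curves}

\subsection{Quasistable divisors}

Let $\Gamma$ be a compact connected metric graph with a base point $x$, and let $D$ be a divisor of degree zero on $\Gamma$. Choose a vertex set containing $x$ and the support of $D$. For a set $A$ of vertices, let $k_A$ be the number of edges joining $A$ to its complement.

\begin{dfn}
The divisor $D$ is \textbf{quasistable} if, for every non-empty proper subset $A$ of the vertices,
\begin{equation}\label{QS}
D(A)\le k_A/2,\quad\text{with strict inequality if }x\in A.
\end{equation}
A line bundle on a nodal curve with a smooth marked point $x$ is quasistable if its multidegree is.
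\end{dfn}

Passing to complements, \eqref{QS} is equivalent to
\begin{equation}\label{QS2}
D(A)\ge -k_A/2,\quad\text{with strict inequality if }x\notin A.
\end{equation}
The condition does not depend on the vertex set, and it is preserved by contracting edges. The zero divisor is quasistable. The following observation, which also underlies \cite{Du}, is our reason for using this notion.

\begin{lem}\label{Sections}
A non-zero section of a quasistable line bundle $L$ vanishes nowhere. In particular, $H^0(L(-x))=0$.
\end{lem}

\begin{proof}
Let $A$ be the set of components on which the section is not identically zero. If $A$ is a proper subset, then the section vanishes at the $k_A$ nodes joining $A$ to its complement. Hence $\deg L|_A\ge k_A>k_A/2$, contradicting \eqref{QS}. So the section has only finitely many zeros, and it has none because $\deg L=0$.
\end{proof}

For a continuous piecewise linear function $\alpha$ on $\Gamma$ with integer slopes, let $\dv\alpha$ be the divisor of sums of outgoing slopes. The next lemma is due to Abreu and Pacini \cite{AP}; see also \cite{HMPPS}. We include a proof since it defines the objects in our formula.

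\begin{lem}\label{Twist}
For each $D$ of degree zero, there is a unique $\alpha$ with $\alpha(x)=0$ such that $D-\dv\alpha$ is quasistable.

Suppose that $x$ and $D$ are supported on the vertices of a fixed graph $G$. Then the orthant of edge lengths of $G$ is covered by finitely many rational polyhedral cones with the following property. On each cone, $\alpha$ has constant slopes and at most one break point in each edge, and the position of the break point is linear in the edge lengths. The formation of $\alpha$ commutes with contraction of edges.
\end{lem}

\begin{proof}
Suppose that $D'$ and $D'+\dv\varphi$ are both quasistable, with $\varphi$ non-constant. Let $A$ be the set where $\varphi$ is minimal. Then $(\dv\varphi)(A)\ge k_A$. By \eqref{QS2}, we get $(D'+\dv\varphi)(A)\ge k_A/2$, strictly if $x\notin A$. This contradicts \eqref{QS} and proves uniqueness.

For existence, first assume that the edge lengths are rational. After rescaling and subdividing, all edges have length one. Consider
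\[
\mathcal E(\alpha)=\frac12\sum_{\text{edges }VV'}\big(\alpha(V)-\alpha(V')\big)^2+\sum_V D(V)\alpha(V)
\]
on integer-valued functions on the vertices. It is unchanged by adding a constant to $\alpha$. Among its finitely many minimizers with $\alpha(x)=0$, choose one for which $\sum_V\alpha(V)$ is largest. We have
\[
0\le\mathcal E(\alpha-1_A)-\mathcal E(\alpha)=k_A/2-(D-\dv\alpha)(A).
\]
If equality held with $x\in A$, then $\alpha-1_A+1$ would be a minimizer with a larger sum. So $D-\dv\alpha$ is quasistable.

By \eqref{QS} and \eqref{QS2}, a quasistable divisor is effective of degree at most one in the interior of each edge of $G$, and its coefficients at the vertices are bounded. So $\alpha$ has at most one break per edge. Its slopes are bounded by the degree of the positive part of $\dv\alpha$. Hence only finitely many patterns of breaks and slopes occur.

For each pattern, consider the non-negative lengths of the pieces for which the slopes integrate to a function. They form a rational polyhedral cone. Since contraction preserves quasistability, every point of this cone solves the problem on the corresponding metric graph. By uniqueness, the cone maps injectively to the orthant of edge lengths. The images are closed and contain all rational points, so they cover the orthant.
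\end{proof}

\subsection{Nearly balanced maps}\label{Nearly}

Now attach $n$ legs to $\Gamma$ at vertices $V_1,\dots,V_n$. Fix a quasistable divisor $D$ supported on the vertices, and a point $w\in N_\RR$. For $a=0,\dots,m$, let $\alpha_a$ be the function which Lemma~\ref{Twist} assigns to $D-\sum_i v_{i,a}V_i$. Put $h_a=w_a+\alpha_a$, and extend it to the $i$-th leg with slope $v_{i,a}$. Since $D$ is quasistable, $h_0=0$. We obtain a map
\[
h=(h_0,\dots,h_m)\colon\Gamma\to N_\RR .
\]
It is the unique map of degree $\Delta$ with $h(x)=w$ such that every $D-\dv h_a$ is quasistable, where $\dv$ now includes the slopes on the legs. It exists for \emph{every} metric on $\Gamma$. If $D=0$ and there is a balanced map of degree $\Delta$ with $x\mapsto w$, then $h$ is that map.

We subdivide the edges and legs of $\Gamma$ at the break points of $h$ and at the points where $h$ passes from one relatively open cone of $\Sigma$ to another. We call this the \textbf{minimal subdivision}.

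It is compatible with degenerating the lengths and the point $w$ to the boundary of a cone on which the combinatorial type is constant. Indeed, colliding break points in the interior of an edge cannot cancel, because each $D-\dv h_a$ is effective there. Any other new vertex lies in a cone $\tau$ whose span does not contain the slope of $h$, and the same is then true for every face of $\tau$.

\section{Descendant log Gromov--Witten invariants of linear spaces}

\subsection{The tautological bundle}

Let $z_0,\dots,z_m$ be the coordinates on $\CC^{m+1}$, and let $t_a=z_a/z_0$. Write $\cL_a$ for the line bundle on $\cA$ given by the function $w_a$. Its pullback to $X$ is $t_a\cO_X$. The trivializations $t_a$ identify the $T$-torsor $X\to\cA$ with the locus in $\bigoplus_a\cL_a$ where all coordinates are non-zero and the zeroth coordinate equals $1$. Write $\bt=(t_0,\dots,t_m)$ for the tautological section over $X$. The sheaf
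\[
\cS=\big(\Lambda\otimes\CC(X)\big)\cap\bigoplus_{a=0}^m\cL_a
\]
is $T$-equivariant, so it descends to $\cA$. Let $\cQ=(\bigoplus_a\cL_a)/\cS$. The following lemma is essentially contained in \cite{BEST}.

\begin{lem}\label{Bundle}
\begin{enumerate}
\item $\cS$ is a subbundle of $\bigoplus_a\cL_a$. It has a filtration with quotients $\cL_{\sigma_0},\dots,\cL_{\sigma_r}$.
\item $Y$ is the zero scheme of the image of $\bt$ in $\cQ|_X$. The map $Y\to\cA$ is smooth, and $\cS|_Y=\cO_Y\bt\oplus T_Y^{\log}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a cone $\tau\in\Sigma$ and order $\{0,\dots,m\}$ so that the coordinates are non-increasing on $\tau$. Let $B=\{b_0,\dots,b_r\}$ be the greedy basis of $\sM$ for this order, so that $\sigma_j=w_{b_j}$ on $\tau$. For $a\notin B$, the form $z_a|_\Lambda$ is a linear combination of those $z_b$, $b\in B$, which precede it. For these $b$, we have $\cL_b\subset\cL_a$ on the chart of $\tau$. So on this chart, $\cS$ is the graph of a map $\bigoplus_{b\in B}\cL_b\to\bigoplus_{a\notin B}\cL_a$. Hence $\cS$ is a subbundle, and $\det\cS=\det\Lambda\otimes\cL_{\sigma_0+\dots+\sigma_r}$ inside $\det\Lambda\otimes\CC(X)$.

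Now take a general complete flag $\Lambda_0\subset\dots\subset\Lambda_r=\Lambda$. The matroid of $\Lambda_j$ is the truncation of $\sM$ to rank $j+1$, with greedy basis $b_0,\dots,b_j$. The corresponding subbundles filter $\cS$, and comparing their determinants gives the quotients.

(2) Let $\cS^\circ$ be the open subset of the total space of $\cS$ where all coordinates are non-zero. The zero scheme in question is the slice $Y'$ of $\cS^\circ$ where the zeroth coordinate is $1$. Since $\cS^\circ\cong Y'\times\GG_m$, the map $Y'\to\cA$ is smooth. So $Y'\cap T=U$ is dense in $Y'$, and $Y'=Y$. Finally, $T_Y^{\log}=T_{Y/\cA}$ is the kernel of the zeroth coordinate $\cS|_Y\to\cO_Y$, and this map is split by $\bt$.
\end{proof}

\subsection{The moduli space}\label{Moduli}

Let $\fM$ be the stack of basic prestable log maps to $\cA$ with the same genus and contact orders as $\cM$. By \cite{AW}, it is log smooth of pure dimension $3g-2+n$, and the map $\cM\to\fM$ is strict. The virtual class of \cite{GS,AC} is the one defined by the relative obstruction theory $\mathbf R\pi_*f^*T_Y^{\log}$ over $\fM$.

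Let $\fM^\circ\subset\fM$ be the locus where the tropical map is balanced and the domain is the minimal subdivision of its stabilization. These conditions depend only on the combinatorial type. They are preserved under generization by \S\ref{Nearly}, so $\fM^\circ$ is open.

\begin{lem}\label{Lifts}
$\cM$ is the stack of objects $h\colon C\to\cA$ of $\fM^\circ$ together with a lift of $h$ to $Y$.
\end{lem}

\begin{proof}
Since $Y\to\cA$ is strict, a basic log map to $Y$ is an object of $\fM$ together with a lift. Its tropicalization is balanced, because the $\cL_a$ are trivial on $X$. It remains to compare the stability conditions.

Suppose that a vertex $V$ lies in the relative interior of the cone $\tau$. The monomials in $\tau^\perp$ restrict to rational functions on the component $C_V$. Their zeros and poles lie at the special points, with orders given by the slopes. So $C_V$ is contracted exactly if all slopes at $V$ lie in the span of $\tau$. By balancing, the map is therefore stable exactly if each unstable vertex is bivalent with slope outside this span. This says that the subdivision is minimal.
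\end{proof}

\subsection{The ambient stack}\label{Ambient}

Let $\Jbar$ be the stack of prestable curves $(C,x,p_1,\dots,p_n)$ of genus $g$ with a quasistable line bundle $L$ which is trivialized at $x$ and has positive degree on every unstable component. This is the universal compactified Jacobian for a small perturbation of the trivial stability condition \cite{Es,KP,Me}, in the form used in \cite{HMPPS}. It is a smooth proper Deligne--Mumford stack of dimension $4g-2+n$. The singular curves form a normal crossings divisor, which defines its log structure.

A point of the tropicalization of $\Jbar\times\cA$ is a triple $(\Gamma,D,w)$ as in \S\ref{Nearly}, where $D$ is the multidegree of $L$. The map $h$ and the minimal subdivision are canonical, compatible with faces, and piecewise linear in this point. So there is a smooth log alteration of $\Jbar\times\cA$ on whose open cones their combinatorial type is constant and the positions of all vertices are integral linear functions. Choose one, and let
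\[
\cB\to\Jbar\times X\qquad\text{and}\qquad\cB_Y\to\Jbar\times Y
\]
be its pullbacks. Both are smooth and proper, since $X$ and $Y$ are smooth over $\cA$.

The minimal subdivision defines a log curve $\pi\colon\cC\to\cB$, and $h$ defines a log map $h\colon\cC\to\cA$. We write $L$ for the pullback to $\cC$ of the universal line bundle. By construction:
\begin{enumerate}
\item[(B1)] each $L_a:=L\otimes h^*\cL_a$ is quasistable on every fiber of $\pi$;
\item[(B2)] $h\circ x$ is the composition $\cB\to X\to\cA$.
\end{enumerate}
This completes the definition of the terms in \eqref{Omega}. The class $\psi_i$ on $\cB$ is $c_1(p_i^*\omega_\pi)$.

\section{Proof of the formula}

\subsection{Log maps $\to$ zeros of a section}

Let $\fN$ be the stack parametrizing an object $h\colon C\to\cA$ of $\fM^\circ$, a line bundle $L$ on $C$ of multidegree zero trivialized at $x$, and a lift $y\in Y$ of $h(x)$. The map $\fN\to\fM^\circ$ is representable and smooth, and we make it strict. Its relative tangent bundle is
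\begin{equation}\label{Tangent}
T_{\fN/\fM}=R^1\pi_*\cO\oplus y^*T_Y^{\log}.
\end{equation}

The following construction applies both over $\fN$ and over $\cB_Y$. Put $K=L\otimes h^*\cS$. It is a subbundle of $\bigoplus_aL_a$, and every $L_a=L\otimes h^*\cL_a$ is quasistable. By Lemma~\ref{Sections}, $K(-x)$ has no sections on any fiber. So
\[
\cV=R^1\pi_*K(-x)
\]
is a vector bundle whose formation commutes with base change. By Lemma~\ref{Bundle}(1), $K$ has rank $r+1$ and degree $-\sum_{i,j}\sigma_j(v_i)$, so $\cV$ has rank $R$. The point $y\in Y$ and the trivialization of $x^*L$ give a section $\bt(y)$ of $x^*K$. Let $s\in H^0(\cV)$ be its image under the connecting map of
\[
0\to K(-x)\to K\to K|_x\to0 .
\]
Thus $s$ vanishes after a base change exactly if $\bt(y)$ extends to a section of $K$ there, and the extension is then unique.

All coordinates of $\bt(y)$ are non-zero. So Lemma~\ref{Sections} gives the key point:
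\begin{equation}\label{Key}
\text{\emph{each coordinate of an extension of $\bt(y)$ is a nowhere vanishing section of $L_a$.}}
\end{equation}

\begin{prop}\label{Kuranishi}
The zero scheme of $s$ in $\fN$ is $\cM$, and $[\cM]^{\vir}$ is the localized top Chern class of $(\cV,s)$.
\end{prop}

\begin{proof}
Consider an extension of $\bt(y)$ over some base. By \eqref{Key}, its zeroth coordinate trivializes $L=L_0$, compatibly with the trivialization at $x$. The extension becomes a section of $h^*\cS$ with nowhere vanishing coordinates and zeroth coordinate $1$. By Lemma~\ref{Bundle}(2), this is a lift $f\colon C\to Y$ of $h$, and $f(x)=y$. Conversely, a lift $f$ gives $L=\cO$, the point $y=f(x)$, and the extension $f^*\bt$. These constructions are mutually inverse, so the first claim follows from Lemma~\ref{Lifts}.

We may replace $\fN$ by a Deligne--Mumford open neighborhood of $\cM$. Let $\operatorname{seg}(\cM,\fN)$ be the Segre class and $d=\dim\fN-R$. By \cite[Prop.~6.1 and \S14.1]{Fu}, the localized top Chern class is
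\begin{equation}\label{Loc}
\big\{c(\cV)\cap\operatorname{seg}(\cM,\fN)\big\}_d .
\end{equation}

We compute the virtual class by Siebert's argument \cite{Si}. Choose a resolution $[E_0\to E_1]$ of $\mathbf R\pi_*f^*T_Y^{\log}$ by vector bundles. The virtual class is the part of $c(E_1)\cap\operatorname{seg}(C')$ of the virtual dimension, where $C'\subset E_1$ is the cone for which $[C'/E_0]$ is the intrinsic normal cone of $\cM$ over $\fM$. This intrinsic normal cone is also $[C_{\cM/\fN}/T_{\fN/\fM}]$. The fiber product of $C'$ and $C_{\cM/\fN}$ over it is a cone which is both an extension of $C'$ by $T_{\fN/\fM}$ and an extension of $C_{\cM/\fN}$ by $E_0$. By \cite[Ex.~4.1.6]{Fu}, the virtual class is therefore the corresponding part of
\[
c\big(T_{\fN/\fM}-\mathbf R\pi_*f^*T_Y^{\log}\big)\cap\operatorname{seg}(\cM,\fN).
\]

Over $\cM$, we have $K=\cO\oplus f^*T_Y^{\log}$ by Lemma~\ref{Bundle}(2). Using \eqref{Tangent}, we find in $K$-theory that
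\[
\cV=-\mathbf R\pi_*K(-x)=R^1\pi_*\cO+y^*T_Y^{\log}-\mathbf R\pi_*f^*T_Y^{\log}=T_{\fN/\fM}-\mathbf R\pi_*f^*T_Y^{\log}.
\]
So $d$ is the virtual dimension, and the virtual class is \eqref{Loc}.
\end{proof}

\begin{rmk}
The Jacobian cannot be omitted, even though $L$ is trivial along $\cM$. Setting $L=\cO$ from the start gives the same zero scheme, but removes $R^1\pi_*\cO$ from \eqref{Tangent}. The resulting class is then $(-1)^g\lambda_g\cap[\cM]^{\vir}$.
\end{rmk}

\subsection{Compactifying the ambient space}

The stack $\fN$ is not proper, so Proposition~\ref{Kuranishi} does not yet compute anything. We now show that $\cB_Y$ compactifies it, up to a log alteration, without creating new zeros of $s$. Let $\cB_Y^\circ\subset\cB_Y$ be the open substack where all $L_a$ have multidegree zero.

\begin{prop}\label{Compare}
The zero scheme $Z$ of $s$ in $\cB_Y$ is contained in $\cB_Y^\circ$. The data $(\cC,h,L,y)$ define a log alteration $\cB_Y^\circ\to\fN$.
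\end{prop}

\begin{proof}
The first claim is \eqref{Key}.

Over $\cB_Y^\circ$, the bundle $L=L_0$ has multidegree zero, so the curve parametrized by $\Jbar$ is stable. Each $h^*\cL_a$ has multidegree zero, so $h$ is balanced. The curve $\cC$ is the minimal subdivision. Hence we have a log morphism $\cB_Y^\circ\to\fN$.

On the other hand, a line bundle of multidegree zero descends to the stabilization of the curve. This gives a log morphism $\fN\to\Jbar\times Y$. We claim that $\cB_Y^\circ$ is the fs fiber product of $\cB_Y$ and $\fN$ over $\Jbar\times Y$, which proves the proposition.

Consider a point of this fiber product over an fs log scheme $S$. It gives a stable log curve over $S$ with a line bundle of multidegree zero, and two piecewise linear maps on subdivisions of this curve. One is the map $h$ coming from $\cB_Y$, and the other is a balanced map $h'$ coming from $\fN$. They have the same slopes on the legs and the same value at $x$. At a geometric point of $S$, evaluate both maps on any point in the interior of the dual cone of the characteristic monoid. The zero divisor is quasistable, so the results agree by the uniqueness in Lemma~\ref{Twist}. Hence $h=h'$.

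In particular, $S$ maps into $\cB_Y^\circ$. Both subdivisions are the minimal one, so they are uniquely isomorphic over the stable curve. A log map to $\cA$ is determined by its tropicalization. So the given point of $\fN$ is the one induced from $\cB_Y^\circ$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainFormula} and Corollary~\ref{MatroidCor}]
Let $[Z]^{\vir}$ be the localized top Chern class of $(\cV,s)$ on $\cB_Y$. The pair $(\cV,s)$ on $\cB_Y^\circ$ is pulled back from $\fN$. So Propositions~\ref{Kuranishi} and~\ref{Compare} show that $Z$ is the preimage of $\cM$ under the log alteration $\cB_Y^\circ\to\fN$. This defines $\nu$. Both $\cB_Y^\circ$ and $\fN$ are log smooth, so the alteration is proper and birational. Localized Chern classes commute with proper pushforward, and hence $\nu_*[Z]^{\vir}=[\cM]^{\vir}$.

The pushforward of $[Z]^{\vir}$ to $\cB_Y$ is $c_R(\cV)\cap[\cB_Y]$. By Lemma~\ref{Bundle}(1), we have $\cV=-\mathbf R\pi_*F(-x)$ in $K$-theory. By Lemma~\ref{Bundle}(2) and (B2), $\cB_Y\subset\cB$ is the zero scheme of a section of $x^*h^*\cQ$. It has the expected codimension $m-r$, so its class is $c_{m-r}(x^*h^*\cQ)$. The bundles $x^*h^*\cL_a$ and $x^*L$ are trivial, so this class equals $c_{m-r}(-x^*F)$. Therefore $\iota_*[Z]^{\vir}=\Omega_\sM\cap[\cB]$.

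Over $Z$, the marked curve $\cC$ and the map $h$ are pulled back from $\cM$. So the insertions on the two sides of \eqref{Numbers} have the same pullback to $Z$, and \eqref{Numbers} follows from the projection formula. The same argument applies to the pushforwards to $\Mbar_{g,n+1}$. The corollary follows because $(\cB,\cC,L,h)$ does not involve $\Lambda$, and $F$ involves only the functions \eqref{sigma}.
\end{proof}

\begin{rmk}\label{Products}
We will need the following variant. Take finitely many moduli stacks $\cM_V$ as above, and a log alteration $\fM'\to\prod_V\fM_V^\circ$. The pullback of $\prod_V\cM_V$ has a virtual class relative to $\fM'$. The proof of Proposition~\ref{Kuranishi} is unchanged after taking products and base change to $\fM'$. Now let $\cB'$ be a smooth log alteration of $\prod_V\cB_V$ whose multidegree zero locus maps to $\fM'$. Then the preceding proof shows that this virtual class is computed by $\prod_V\Omega_{\sM_V}\cap[\cB']$.
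\end{rmk}

\section{The correspondence theorem}

\subsection{Degenerations}\label{Degen}

Let $W$ be a tropically smooth subvariety of a torus with cocharacter lattice $N$. After a base change in $t$, there is a unimodular regular polyhedral decomposition $\sP$ of $N_\RR$ in which $\trop W$ is a subcomplex. The closure of $W$ in the associated toric degeneration is a projective simple normal crossings degeneration \cite{HK,IKMZ}. Its general fiber is $\overline W$, with boundary $\partial\overline W=\overline W\setminus W$.

A continuous function $\varphi$ which is integral affine on the cells of $\sP$ defines a divisor on the toric degeneration. We take each insertion $\gamma_i$ to be a polynomial in the classes of such functions. Every class on the general toric fiber extends in this way. As in \cite{MR}, we allow $s_i>0$ only if $v_i=0$.

\begin{dfn}
A \textbf{tropical curve in $\trop W$} is a connected metric graph $\Gamma$ with $n$ legs and vertex genera $g_V$, together with a balanced map to $\trop W$. Each edge or leg maps affinely into a cell of $\sP$ with integral slope, the legs have slopes $\Delta$, and no bounded edge is contracted. A vertex with $2g_V-2+\val(V)\le0$ must be bivalent, with slope not parallel to the smallest cell containing it. The genus of $\Gamma$ is $b_1(\Gamma)+\sum g_V$, and the weight $w(E)$ of an edge is the divisibility of its slope. We call $\Gamma$ \textbf{rigid} if it has no deformation preserving the slopes and the cells of its vertices and edges.
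\end{dfn}

Rigidity is relative to $\sP$, so it does not exclude superabundant curves. There are finitely many combinatorial types of given genus and degree, cf.\ \cite[Prop.~2.1]{NS}, hence finitely many rigid curves.

For a vertex $V$ at the point $q$, let $U_V=\ini_qW$. For a bounded edge $E$, let $U_E$ be the quotient of the initial degeneration at an interior point of $E$ by the one-parameter subgroup in the direction of $E$.

\begin{lem}\label{Linear}
In suitable lattice coordinates, $U_V$ and $U_E$ are linear spaces. The coordinates and the matroids $\sM_V$ and $\sM_E$ can be read off from $\trop W$.
\end{lem}

\begin{proof}
Choose coordinates in which the star of $\trop W$ at $q$ is the Bergman fan of a matroid $\sM$. The initial degeneration is smooth and equidimensional, and its tropicalization has degree one. So its closure in projective space is linear, cf.\ \cite{KaP}. Its matroid is $\sM$, since a loopless matroid is determined by its Bergman fan.

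Now let $q$ be an interior point of $E$. The direction of $E$ lies in the lineality space of the Bergman fan, which is spanned by the indicator vectors of the connected components of $\sM$. Choose an element $a_k$ in each component, with $a_0=0$. Use the coordinates $z_a/z_{a_k}$, for $a\ne a_k$ in the $k$-th component, and $z_{a_k}/z_0$ for $k\neq0$. They split the torus as $T'\times T''$ and the linear space as $U'\times T''$, where $U'\subset T'$ is defined by affine linear equations. So $U_E=U'\times(T''/\GG_m)$ is a linear space.
\end{proof}

For each vertex $V$, choose a fan as in \S\ref{MainResults} which refines the star of $\sP$ at $V$ and contains the rays of the adjacent edges. Let $Y_V$ be the resulting compactification of $U_V$. Let $\cM'_V$ be the stack of stable log maps to $Y_V$ of genus $g_V$ whose contact orders are the outgoing slopes at $V$, without an extra marking. If the $i$-th leg is attached to $V$, then taking the linear parts at $V$ of the functions $\varphi$ turns $\gamma_i$ into a class $\gamma_{i,V}$ on the Artin fan of $Y_V$.

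Evaluation at the two halves of a bounded edge $E$ takes values in compactifications of $U_E$. Choose a smooth toroidal compactification of $\prod_EU_E\times U_E$ in which the closure $\Theta_\Gamma$ of the diagonal meets the strata transversely. Let $\cM_\Gamma$ be a log alteration of $\prod_V\cM'_V$ which maps to it, with its induced virtual class.

We use the log degeneration formula in the following form. It combines the decomposition theorem of \cite{ACGS} with the gluing theorem of \cite{Ra,MaR1}. See also \cite{MaR2} for its iterable version, and \cite{Pa2} for Parker's version.

\begin{thm}[\cite{ACGS,Ra,MaR1}]\label{DegFormula}
We have
\[
\big\langle\psi^{s_1}\gamma_1,\dots,\psi^{s_n}\gamma_n\big\rangle^{\overline W(\log\partial\overline W)}_{g,\Delta}
=\sum_{\Gamma\ \mathrm{rigid}}\frac{\prod_Ew(E)}{|\Aut(\Gamma)|}\int_{[\cM_\Gamma]^{\vir}}\ev^*[\Theta_\Gamma]\prod_i\psi_i^{s_i}\ev_i^*\gamma_{i,V},
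\]
where $E$ runs over the bounded edges.
\end{thm}

\subsection{The diagonal}

It remains to express $[\Theta_\Gamma]$ in terms of matroids. Fran\c cois and Rau \cite{FR} cut out the diagonal of a Bergman fan by piecewise linear functions. We give an algebraic version. In the notation of \S\ref{MainResults}, put
\[
\mu(w,w')=\min_a(w'_a-w_a),\qquad
\delta_\sM=c_r\Big(\sum_{j=0}^r\cL_{\sigma_j(w)+\mu}-\cL_\mu\Big).
\]
Thus $\delta_\sM$ is a piecewise polynomial on $N_\RR\times N_\RR$.

\begin{lem}\label{Diagonal}
Let $X'\to X\times X$ be a smooth projective toric modification on whose cones $\mu$ is linear, and let $Y'\subset X'$ be the closure of $U\times U$. Then the closure of the diagonal of $U$ meets the strata of $Y'$ transversely and has class $\delta_\sM\cap[Y']$.
\end{lem}

\begin{proof}
By Lemma~\ref{Bundle}(2), $Y'$ is the scheme-theoretic preimage of $Y\times Y$ and is smooth. Pull back $\cS$ and $\bt$ from the first factor, and let $\bt'$ be the tautological vector of the second factor. By the definition of $\mu$, the vector $\bt'$ is a nowhere vanishing section of $\bigoplus_a\cL_{w_a+\mu}$. So $(t'_a/t_a)_a$ defines a toric morphism $\rho\colon X'\to\PP^m$.

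On $Y'$, the section $\bt'$ lies in the subbundle $\cS\otimes\cL_\mu$, because it does so on $U\times U$. Its image in the rank $r$ bundle $(\cS/\cO\bt)\otimes\cL_\mu$ has zero scheme $Y'\cap\rho^{-1}(1)$. Now $\rho^{-1}(T)\cong X''\times T$, where $X''$ is the toric variety of the subfan supported on the diagonal of $N_\RR\times N_\RR$. Hence the zero scheme is the preimage of $Y$ in $X''$. By Lemma~\ref{Bundle}(2), this is the closure of the diagonal, and it is smooth over the Artin fan. It has codimension $r$, so its class is the top Chern class $\delta_\sM$.
\end{proof}

\subsection{The multiplicities}

Let $\Gamma$ be rigid. For each vertex $V$, add a marking $x_V$ of contact order zero. Let $\cM_V$ be the resulting moduli stack, and let $(\cB_V,h_V,\Omega_{\sM_V})$ be the data of \S\ref{MainResults}. If $2g_V-2+\val(V)>0$, put
\[
\eta_V=\frac{\psi_{x_V}}{2g_V-2+\val(V)}.
\]
Otherwise $V$ is bivalent with slopes $\pm v\ne0$. In that case, choose a strictly convex piecewise linear function $\varphi$ on the fan at $V$, and put $\eta_V=-c_1(x_V^*h_V^*\cL_\varphi)/(\varphi(v)+\varphi(-v))$.

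Each half of a bounded edge $E$ is a leg of one of the maps $h_V$. The positions of these two legs modulo the direction of $E$ are piecewise linear functions on the tropicalization of $\prod_V\cB_V$. Substituting them into $\delta_{\sM_E}$ gives a class $\delta_E$ on a smooth log alteration $\cB_\Gamma$ of $\prod_V\cB_V$.

\begin{dfn}
The \textbf{multiplicity} of $\Gamma$ is
\begin{equation}\label{MultGamma}
\Mult(\Gamma)=\frac{\prod_Ew(E)}{|\Aut(\Gamma)|}\int_{\cB_\Gamma}\prod_V\eta_V\,\Omega_{\sM_V}\ \prod_E\delta_E\ \prod_i\psi_i^{s_i}\,(h_V\circ p_i)^*\gamma_{i,V}.
\end{equation}
\end{dfn}

By Lemma~\ref{Linear}, this involves only tropical data.

\begin{proof}[Proof of Theorem~\ref{MainCorr}]
We show that $\Mult(\Gamma)$ is the term of $\Gamma$ in Theorem~\ref{DegFormula}. By Lemmas~\ref{Linear} and~\ref{Diagonal}, we have $[\Theta_\Gamma]=\prod_E\delta_{\sM_E}$. Because of transversality, this persists under further toroidal modification. The tropicalization of the evaluation map at a leg is the position of that leg modulo its direction. So $\ev^*[\Theta_\Gamma]$ is the piecewise polynomial $\prod_E\delta_E$.

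The map $\cM_V\to\cM'_V$ forgetting $x_V$ is the universal curve. It is flat and saturated, and it is compatible with virtual classes, also after log alteration of the base. The class $\eta_V$ has degree one on its fibers. If $V$ carries a marking with $s_i>0$, then $\eta_V$ is a multiple of $\psi_{x_V}$, which annihilates the difference between $\psi_i$ and its pullback. So the integral is unchanged if we replace each $\cM'_V$ by $\cM_V$ and insert $\prod_V\eta_V$.

The integrand is now built from the universal curves and their maps to the Artin fans. By Theorem~\ref{MainFormula} in the form of Remark~\ref{Products}, the integral equals the one in \eqref{MultGamma}.
\end{proof}

\begin{rmk}
The sum $\sum_\Gamma\Mult(\Gamma)$ can be written down for a smooth tropical variety which is not a tropicalization. We do not prove that it is then independent of the choices made.
\end{rmk}

\section{Applications: toric varieties, constant maps and Hurwitz numbers}

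\subsection{Known cases}

We first check Theorem~\ref{MainFormula} against three familiar formulas.

\begin{eg}
In genus zero, quasistable line bundles are trivial. The sequence $0\to\cS\to\bigoplus\cL_a\to\cQ\to0$ then gives $\cV=\pi_*(h^*\cQ(-x))$. So $\Omega_\sM$ is the Euler class of $\pi_*h^*\cQ$, and we recover the quantum Lefschetz formula.
\end{eg}

\begin{eg}
For $U=T$, we have $\cS=\bigoplus_a\cL_a$, so $\Omega_\sM=\prod_{a=0}^mc_g(R^1\pi_*L_a(-x))$. The factor with $a=0$ cuts out the zero section of $\Jbar$. The others restrict to it as log double ramification cycles, in their Brill--Noether form \cite{Mo}. This recovers the description of toric invariants in \cite{RUK}.
\end{eg}

\begin{eg}
If all $v_i$ are zero, then $h$ is constant on each fiber and $\cV=R^1\pi_*L(-x)\otimes(\cO\oplus T_Y^{\log})$. The first summand cuts out the zero section of $\Jbar$. The second restricts to $\mathbb E^\vee\otimes T_Y^{\log}$, where $\mathbb E$ is the Hodge bundle. This is the usual obstruction bundle for constant maps.
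\end{eg}

\subsection{Hurwitz numbers}

The ELSV formula \cite{ELSV} writes Hurwitz numbers with one arbitrary ramification profile as intersection numbers. Theorem~\ref{MainFormula} gives such a formula for any number of profiles.

Let $m\ge2$, and let $\mu^0,\dots,\mu^m$ be partitions of $d>0$ with $n$ parts in total. Assume the Riemann--Hurwitz relation $2g-2+n=(m-1)d$. Let $H_g(\mu^0,\dots,\mu^m)$ be the automorphism-weighted number of connected covers of $\PP^1$ with these profiles over $m+1$ given points, with the $n$ preimages labelled. Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $N$, and put $\epsilon_0=-\sum_{a>0}\epsilon_a$. Let $\Delta$ consist of one vector $k\epsilon_a$ for each part $k$ of each $\mu^a$.

\begin{cor}
Let $h^{(1)}\ge h^{(2)}$ be the pointwise largest and second largest of the functions $h_0,\dots,h_m$ on $\cC$, and let $F=L\otimes(\cL_{h^{(1)}}\oplus\cL_{h^{(2)}})$. Then
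\[
H_g(\mu^0,\dots,\mu^m)=\frac1{(m-1)d}\int_{\cB}\psi_x\;c_{m-1}(-x^*F)\;c_{2g+(m-1)d}\big(-\mathbf R\pi_*F(-x)\big).
\]
\end{cor}

\begin{proof}
The complement of $m+1$ points in $\PP^1$ is a linear space whose matroid is uniform of rank two. The Hurwitz number is the degree of the zero-dimensional relative virtual class \cite{OP}, and hence of the log virtual class \cite{AMW}. Adding the marking $x$ and inserting $\psi_x$ multiplies it by $2g-2+n=(m-1)d$. The function $\sigma_0+\sigma_1$ takes the value $1$ on $\epsilon_a$ for $a>0$ and the value $-1$ on $\epsilon_0$. So $R=2g+(m-1)d$, and the claim is \eqref{Numbers}.
\end{proof}

\begin{rmk}
For calculations, one can remove the Jacobian from all of these formulas. The Abel--Jacobi map $(y_1,\dots,y_g)\mapsto\cO(y_1+\dots+y_g-gx)$ has degree $g!$. By Lemma~\ref{Twist}, it extends to a log alteration of $\Mbar_{g,n+1+g}$. So an integral over $\cB$ is $1/g!$ times an integral over a log alteration of $\Mbar_{g,n+1+g}\times X$. There, each summand of $F$ is the line bundle of a piecewise linear function on the universal curve. Its Chern classes can be expanded by Grothendieck--Riemann--Roch as in \cite{PRZ,Mo}.
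\end{rmk}

\end{document}
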